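\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=26mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{microtype}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newcommand{\C}{\mathbb C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cT}{\mathcal T}
\newcommand{\hG}{\widehat G}
\newcommand{\norm}[1]{\lVert#1\rVert}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Cay}{Cay}
\title{Weak containment and amenability for principal groupoids and group actions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove that a $\sigma$-compact principal \'etale groupoid with Stonean unit space is amenable if and only if its maximal and reduced $C^*$-algebras coincide. This extends the recent characterization of property A by uniform Roe algebras. Neither principality nor the Stonean hypothesis can be removed, even for group actions. In particular, we construct a free minimal non-amenable action of a finitely generated group $G$ on the Cantor set $X$ such that
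$$C(X)\rtimes_{\max}G=C(X)\rtimes_rG.$$
This answers a question of Willett.
\end{abstract}

\section{Introduction}

By Hulanicki's theorem \cite{Hul}, a discrete group is amenable exactly when its maximal and reduced $C^*$-algebras agree. Renault \cite{Ren} defined both completions for groupoids. Every \'etale groupoid $\cG$ comes with a canonical surjection
$$\lambda:C^*_{\max}(\cG)\longrightarrow C^*_r(\cG),$$
and $\cG$ is said to have \emph{weak containment} if $\lambda$ is injective. For an action of a discrete group $G$ on a compact space $X$, this is the map $C(X)\rtimes_{\max}G\to C(X)\rtimes_rG$. Amenability implies weak containment \cite[Section 5.6]{BO}.

The converse fails for a bundle of groups found by Willett \cite{W15}, and for a principal groupoid found by Alekseev and Finn-Sell \cite{AFS}. Neither construction produces a group action. For actions of exact groups the converse was proved by Matsumura \cite{Mat}. Buss, Echterhoff and Willett extended his theorem to locally compact groups \cite{BEW3}, and Kranz extended it to \'etale groupoids that are strongly amenable at infinity \cite{Kra}. Willett asked what happens for non-exact groups \cite[Section 3]{W15}.

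\begin{question}\label{q}
Suppose that an action of a discrete group on a compact Hausdorff space has weak containment. Must the action be amenable?
\end{question}

Recently Deng and Tian \cite{DT}, and Fu, Li and Zhang \cite{FLZ}, proved that the maximal and reduced uniform Roe algebras of a bounded geometry metric space $Y$ coincide only if $Y$ has property A. The opposite implication is due to \v Spakula and Willett \cite{SW}. By the work of Skandalis, Tu and Yu \cite{STY}, these results say that weak containment and amenability are equivalent for the coarse groupoid of $Y$. In particular, Question~\ref{q} has a positive answer for the action of a countable group on its Stone--\v Cech compactification, with no exactness assumption.

A coarse groupoid is $\sigma$-compact and principal, and its unit space $\beta Y$ is Stonean, that is, compact and extremally disconnected. Our first theorem shows that these properties suffice.

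\begin{theorem}\label{thm:A}
Let $\cG$ be a $\sigma$-compact principal \'etale groupoid whose unit space is Stonean. Then $\cG$ is amenable if and only if
$$\lambda:C^*_{\max}(\cG)\to C^*_r(\cG)$$
is an isomorphism.
\end{theorem}

This applies to every free action of a countable group on a Stonean space, such as the universal minimal flow, or the Furstenberg boundary of a $C^*$-simple group. Our second theorem shows that neither freeness nor the hypothesis on the space can be dropped. It answers Question~\ref{q} in the negative.

\begin{theorem}\label{thm:B}
There is a finitely generated non-exact group $G$, with a quotient $\Gamma$ by a locally finite normal subgroup, for which the following actions have weak containment and are not amenable:
\begin{enumerate}
\item[(1)] the actions of $G$ on the Stonean spaces $\beta\Gamma$ and $\partial_FG$, where $\partial_FG$ is the Furstenberg boundary;
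\item[(2)] a free minimal action of $G$ on the Cantor set $X$.
\end{enumerate}
In (2), the maximal crossed product $C(X)\rtimes_{\max}G$ is simple.
\end{theorem}

Minimal groupoids are inner exact, so inner exactness cannot replace the hypothesis in Kranz's theorem. (The contrary is asserted in an early version of \cite{AD}; the problem is treated as open in \cite{Kra}.)

The proof of Theorem~\ref{thm:A} uses the results of \cite{DT} and \cite{Kra} as input. Its new step places a sequence of large-girth graphs on disjoint clopen towers in the unit space.

For Theorem~\ref{thm:B} we take for $\Gamma$ one of Osajda's small cancellation groups \cite{Os20,Os18}. A partition of unity localizes any element of the crossed product near the relator graphs, where it lifts to a free group. Kirchberg's theorem on $B(\cH)\otimes C^*(F)$ then controls its maximal norm by finite covers of the relators. The extension $G$ is built so that these covers occur in its regular representation.

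Several ideas come from earlier work. The use of property FD to recover a maximal norm is Willett's \cite{W15}, and the passage to a free action follows Alekseev and Finn-Sell \cite{AFS}. The comparison of a crossed product with a tensor product by $B(\cH)$ comes from Buss, Echterhoff and Willett \cite{BEW1}. The partition of unity is a relative form of the usual argument for finite asymptotic dimension of hyperbolic groups \cite{Roe}; see \cite{Sle} for classical small cancellation groups.

Section~\ref{sec:prelim} collects the background on groupoids and crossed products. Section~\ref{sec:towers} constructs the towers. Section~\ref{sec:sc} introduces $\Gamma$ and the partition of unity, and Section~\ref{sec:norm} constructs $G$ and proves the norm estimate. Both main theorems are proved in Section~\ref{sec:main}.

\section{Groupoids and crossed products}\label{sec:prelim}

\subsection{Groupoids and property A}

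Our groupoids are locally compact, Hausdorff and \'etale, with compact unit space. Such a groupoid is amenable if and only if the constant function $1$ is a limit, uniformly on compact sets, of continuous compactly supported positive definite functions \cite[Proposition 2.2.13]{ADR}. A groupoid is \emph{principal} if its isotropy is trivial. We then write $(x,y)$ for the arrow from $y$ to $x$.

Left multiplication extends to an action of $\cG$ on its Stone--\v Cech compactification $\beta\cG$. The action groupoid consists of the pairs $(z,\gamma)$ with $r(z)=r(\gamma)$, regarded as arrows from $\gamma^{-1}z$ to $z$. If it is amenable, $\cG$ is called \emph{strongly amenable at infinity}.

\begin{theorem}[{\cite[Theorem 1.1]{Kra}}]\label{thm:kranz}
An \'etale groupoid which is strongly amenable at infinity and has weak containment is amenable.
\end{theorem}

We use two properties of a Stonean space $X$. A bounded continuous function on an open subset extends continuously to the closure of that subset, which is clopen. Also, by Gleason's theorem \cite{Gle}, there is a $*$-homomorphism $\sigma:\ell^\infty(X)\to C(X)$ which is the identity on $C(X)$.

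Let $(Y,d)$ be a metric space of bounded geometry. An \emph{$(R,\varepsilon,S)$-kernel} is a real positive definite kernel $k$ on $Y$ with
$$k(x,x)=1,\qquad k(x,y)\ge1-\varepsilon\ \text{ if }d(x,y)\le R,\qquad k(x,y)=0\ \text{ if }d(x,y)>S.$$
The space has \emph{property A} if such a kernel exists for all $R,\varepsilon>0$ and some $S=S(R,\varepsilon)$ \cite{W09}. We use the same definition when $d$ takes the value $\infty$.

Property A implies uniform local amenability \cite{BNSWW}. This means that for all $R,\varepsilon>0$ there is $S$ such that every nonempty finite $Z\subseteq Y$ contains a set $Z'$ of diameter at most $S$ with
\begin{equation}\label{eq:ula}
|\{z\in Z\setminus Z':d(z,Z')\le R\}|<\varepsilon|Z'|.
\end{equation}

Write $\C_u[Y]$ for the algebra of bounded finite-propagation operators on $\ell^2(Y)$, with operator norm $\norm{\cdot}_r$ and maximal $C^*$-norm $\norm{\cdot}_{\max}$.

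\begin{theorem}[{\cite[Theorem 1.2, Lemmas 3.4 and 3.7]{DT}}]\label{thm:DT}
Let $Y$ be a metric space of bounded geometry without property A.
\begin{enumerate}
\item[(1)] The norms $\norm{\cdot}_{\max}$ and $\norm{\cdot}_r$ on $\C_u[Y]$ are different.
\item[(2)] There are $L>0$ and a sequence of finite graphs on pairwise disjoint nonempty subsets of $Y$, with all degrees five or six and girth tending to infinity, whose edges join points at distance at most $L$.
\end{enumerate}
\end{theorem}

Part (1) is also contained in \cite[Theorem E]{FLZ}.

\subsection{Crossed products}

A group with an amenable action on a compact space is exact \cite[Theorem 5.1.7]{BO}. Equivariant unital completely positive (ucp) maps induce contractions of maximal crossed products \cite[Lemma 4.8]{BEW2}. Equivariant inclusions induce isometries of reduced crossed products.

\begin{lemma}\label{lem:perm}
Let a countable group $\Lambda$ act on a unital commutative $C^*$-algebra $A$.
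\begin{enumerate}
\item[(1)] Weak containment passes to subgroups of $\Lambda$, to invariant direct summands of $A$, and to the range of an equivariant conditional expectation on $A$.
\item[(2)] If $A$ is the closure of an increasing union of invariant unital subalgebras with weak containment, then $A$ has weak containment.
\item[(3)] Suppose that $A$ has weak containment and is generated by projections. Then every countable set of projections lies in a separable invariant unital subalgebra which has weak containment and is generated by projections.
\end{enumerate}
\end{lemma}

\begin{proof}
In each case of (1), both norms on the smaller algebraic crossed product are inherited from the larger one. For subgroups this follows by inducing representations, and for conditional expectations from the facts just recalled. For (2), enlarging the coefficient algebra preserves the reduced norm and does not increase the maximal norm.

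For (3), consider the separable invariant unital subalgebras generated by projections. Maximal crossed products commute with inductive limits. Hence, if $B$ is such a subalgebra and $a\in B\rtimes_{\rm alg}\Lambda$, the infimum of the maximal norms of $a$ over such subalgebras $B'\supseteq B$ is $\norm a_r$. Countably many of these subalgebras lie in a single one. So there is one $B'$ in which the two norms agree on a countable $\ell^1$-dense subset of $B\rtimes_{\rm alg}\Lambda$. Iterate this construction and take the closure of the union.
\end{proof}

We also need two theorems about free groups. The second is property FD.

\begin{theorem}[{\cite{Kir}, \cite[Theorem 2.2]{LS}}]\label{thm:free}
Let $F$ be a finitely generated free group.
\begin{enumerate}
\item[(1)] $B(\cH)\otimes_{\max}C^*(F)=B(\cH)\otimes_{\min}C^*(F)$ for every Hilbert space $\cH$.
\item[(2)] The direct sum of the regular representations of the finite quotients of $F$ is faithful on the maximal group $C^*$-algebra $C^*(F)$.
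\end{enumerate}
\end{theorem}

\section{Large-girth graphs in principal groupoids}\label{sec:towers}

In this section $\cG$ is as in Theorem~\ref{thm:A}, with unit space $X$. Choose compact open symmetric sets $X\subseteq E_1\subseteq E_2\subseteq\cdots$ which cover $\cG$ and satisfy $E_iE_j\subseteq E_{i+j}$. Each $E_j$ is Stonean, since it is locally homeomorphic to $X$. For $x\ne y$ put
$$d(x,y)=\min\{j:(x,y)\in E_j\},$$
with value $\infty$ for points in different orbits. Since $E_j$ is covered by finitely many bisections, $(X,d)$ has bounded geometry.

\subsection{Property A of the orbits}

\begin{lemma}\label{lem:infinity}
If $(X,d)$ has property A, then $\cG$ is strongly amenable at infinity.
\end{lemma}

\begin{proof}
Let $k_0$ be an $(R,\varepsilon,S)$-kernel, with $R$ and $S$ positive integers. Given arrows $\eta,\eta'$ with the same source $x$, choose compact open bisections $B\ni\eta$ and $B'\ni\eta'$ with the same source $V$. Write $By$ for the range of the arrow of $B$ with source $y$. Let $f(y)=k_0(By,B'y)$ on $V$ and $f=0$ elsewhere, and set
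$$k(\eta,\eta')=\sigma(f)(x).$$
As $\sigma$ is a $C(X)$-module map, $\sigma(f)(x)$ depends only on the germ of $f$ at $x$. Thus $k$ is well defined and continuous. As $f\mapsto\sigma(f)(x)$ is a state, $k$ is positive definite on each source fibre and $k(\eta,\eta)=1$. The sets $E_j$ are clopen, so $k(\eta,\eta')$ is at least $1-\varepsilon$ if $\eta\eta'^{-1}\in E_R$, and vanishes if $\eta\eta'^{-1}\notin E_S$.

For $r(\eta)=r(\gamma)$ put $h(\eta,\gamma)=k(\eta,\gamma^{-1}\eta)$. When $\gamma$ ranges over a compact open bisection $B$, this is a bounded continuous function of $\eta$ on the clopen set $r^{-1}(r(B))$. Therefore $h$ extends continuously to the action groupoid of $\beta\cG$. By density, the extension is positive definite, vanishes for $\gamma\notin E_S$, and lies in $[1-\varepsilon,1]$ for $\gamma\in E_R$. Hence the action groupoid is amenable.
\end{proof}

\subsection{Disjoint towers}

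\begin{lemma}\label{lem:towers}
Suppose that $(X,d)$ does not have property A. Then there are $L>0$, finite connected graphs $J_n$ with vertex sets $Y_n\subseteq X$, and compact open bisections $B_{xy}\ni(x,y)$ for $x,y\in Y_n$, such that:
\begin{enumerate}
\item[(1)] $J_n$ has degrees between three and six, girth at least $n$, and edges of $d$-length at most $L$;
\item[(2)] $d(Y_m,Y_n)>n$ for $m<n$;
\item[(3)] $B_{xy}B_{yz}=B_{xz}$, $B_{xy}^{-1}=B_{yx}$, and $B_{xy}\subseteq E_{d(x,y)}$ for $x\ne y$;
\item[(4)] the clopen sets $V_x=B_{xx}\subseteq X$, for $x\in\bigcup_nY_n$, are pairwise disjoint.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $R,\varepsilon$ such that $X$ has no $(R,\varepsilon,m)$-kernel for any $m$. Kernels on different orbits can be combined, and pointwise limits of kernels are kernels. So for each $m$ some finite subset $Z_m$ of a single orbit has no $(R,\varepsilon,m)$-kernel. The abstract coarse disjoint union of the spaces $(Z_m,d)$ has bounded geometry and fails property A.

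Apply Theorem~\ref{thm:DT}(2) to this space. Only finitely many pairs of points from different $Z_m$ are within distance $L$. We therefore obtain finite connected graphs $H$ in $X$ of arbitrarily large girth, with degrees five or six and edges of length at most $L$.

We proceed by induction, with one extra requirement: for $x\in Y_n$, distinct points of $V_x$ are at distance greater than $2L\rho_n$, where $\rho_n=2^{n+5}|Y_n|$. Suppose that the first $n-1$ stages are complete. Take $H$ as above with very large girth, and write $|H|$ for its number of vertices.

Let $x\in Y_m$ with $m<n$. The balls of radius $\rho_m$ in $H$ about its vertices in $V_x$ are disjoint, and each has at least $\rho_m$ vertices. So $V_x$ contains at most $|H|/\rho_m$ vertices of $H$. Together the earlier sets $V_x$ contain at most $|H|/32$ vertices. The $n$-neighbourhood of $Y_1\cup\dots\cup Y_{n-1}$ is a fixed finite set, so we may assume that it too contains at most $|H|/32$ vertices.

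Delete all these vertices. At least
$$\Bigl(\frac52-\frac6{16}\Bigr)|H|>2|H|$$
edges remain. Successive deletion of vertices of degree at most two therefore leaves a nonempty graph. Let $J_n$ be one of its components. Then (1) and (2) hold.

Fix $o\in Y_n$. Choose compact open bisections $B_{xo}\ni(x,o)$ with a common source $V=B_{oo}$, and put $B_{xy}=B_{xo}B_{yo}^{-1}$. Conditions (3) and (4) hold once $V$ is small enough. Finally, for any $j$ the compact set $E_j\setminus X$ contains no arrow from $x$ to itself, because $\cG$ is principal. It thus contains no arrow with both endpoints in a sufficiently small neighbourhood of $x$. Shrinking $V$ once more gives the extra requirement.
\end{proof}

\begin{proposition}\label{prop:gap}
If $(X,d)$ does not have property A, then $\cG$ does not have weak containment.
\end{proposition}

\begin{proof}
Let $Y$ be the coarse disjoint union of the spaces $(Y_n,d)$. A nonempty set $Z'\subseteq Y_n$ with fewer than $n$ points spans a forest in $J_n$. At least $|Z'|$ edges leave it, and they reach at least $|Z'|/6$ vertices. Hence \eqref{eq:ula} fails for $R=L$ and $\varepsilon=1/6$, and $Y$ does not have property A.

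By Theorem~\ref{thm:DT}(1), there is $T\in\C_u[Y]$ with $\norm T_{\max}>\norm T_r$. Replacing $T$ by $T^*T$, we may assume that it is positive in the maximal completion. For large $m$, the operator $T$ is the direct sum of a matrix on $Y_1\cup\dots\cup Y_m$ and of matrices on the $Y_n$ with $n>m$. The first summand lies in a matrix algebra, which has only one $C^*$-norm. Discarding it, we may assume that $T=\bigoplus_nT_n$, with $T_n$ acting on $\ell^2(Y_n)$. Let the integer $R\ge1$ bound the propagation of $T$.

The sets $B_{xy}$ with $d(x,y)\le R$ are disjoint clopen subsets of $E_R$. The function equal to $T_{xy}$ on $B_{xy}$ extends continuously to the clopen closure of their union. Extending further by zero gives a self-adjoint $f\in C_c(\cG)$. We show that
$$\norm f_r\le\norm T_r<\norm T_{\max}\le\norm f_{\max}.$$

Let $p_n$ be the indicator function of $\bigcup_{x\in Y_n}V_x$, and let $p$ be that of the closure of the union of all the $V_x$. Then
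$$fp_n=p_nf=\sum_{x,y\in Y_n}T_{xy}1_{B_{xy}},\qquad f(1-p)=0.$$
The $1_{B_{xy}}$ are matrix units, so $\norm{fp_n}_r=\norm{T_n}$. Thus $(|f|-\norm T_r)_+\in C^*_r(\cG)$ is annihilated by $1-p$ and by every $p_n$. Its image under the faithful conditional expectation onto $C(X)$ vanishes on a dense set, so the element is zero. This proves the first inequality.

For the last inequality, represent $C_c(\cG)$ on $\ell^2(X)$ by $\pi(a)_{xy}=a(x,y)$, and put $\Phi(a)=1_Y\pi(a)1_Y$. By Lemma~\ref{lem:towers}(2), $\Phi(a)\in\C_u[Y]$. Moreover $\Phi(1)=1$ and $\Phi(f)=T$.

Given $a$, let $C=\pi(a)1_Y$. For each nonzero row $z$ of $C$, choose $\nu(z)\in Y$ with $C_{z,\nu(z)}\ne0$. The fibres of $\nu$ have bounded size, so the nonzero rows split into finitely many sets on which $\nu$ is injective. Within each set, move row $z$ to position $\nu(z)$. This gives finitely many $C_i\in\C_u[Y]$ with
$$\Phi(a^*a)=C^*C=\sum_iC_i^*C_i.$$

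Choose a state $\omega$ on the maximal completion of $\C_u[Y]$ with $\omega(T)=\norm T_{\max}$. Then $\omega\circ\Phi$ is a positive unital functional on $C_c(\cG)$. Its GNS representation is by bounded operators. Indeed, $C_c(\cG)$ is spanned by functions $a$ supported on bisections, and for these $\norm a_\infty^2-a^*a$ is the square of a self-adjoint element of $C(X)$. Hence $\norm f_{\max}\ge\omega(\Phi(f))=\norm T_{\max}$.
\end{proof}

\section{Small cancellation and partitions of unity}\label{sec:sc}

\subsection{Preliminaries on labelled graphs}

Let $S$ be a finite set and $F$ the free group on $S$. In an \emph{$S$-labelled graph}, oriented edges carry labels in $S\cup S^{-1}$. Opposite orientations carry inverse labels, and distinct edges leaving a vertex carry distinct labels. A \emph{piece} of a family of connected labelled graphs is a non-backtracking labelled path which occurs in two different members, or in two places of one member that are not related by a label-preserving automorphism. The family \emph{presents} the quotient of $F$ by the labels of all closed paths.

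\begin{theorem}[{\cite{Os20}, \cite[Section 2, Lemma 2.3 and Section 3]{Os18}}]\label{thm:osajda}
There are a finite set $S$ and finite connected $S$-labelled graphs $\Theta_n$, all regular of the same degree at least three, with girths $g_n\to\infty$, such that:
\begin{enumerate}
\item[(1)] every piece in $\Theta_n$ has length less than $g_n/1000$;
\item[(2)] every finite subfamily presents a hyperbolic group which acts properly and cocompactly on a CAT(0) cube complex.
\end{enumerate}
\end{theorem}

Here the $\Theta_n$ are the $\mathbb Z/2$-homology covers of the labelled graphs constructed in \cite{Os20}. Put
$$M_k=\max_{n\le k}\diam\Theta_n,\qquad \beta_k=(2|S|+1)^{2M_k},\qquad r_k=k\beta_k.$$
After passing to a subsequence, we assume that $(g_n)$ is strictly increasing and that
\begin{equation}\label{eq:lacunary}
g_{k+1}\ge10^4r_k\qquad(k\ge1).
\end{equation}

Let $\Gamma$ be the group presented by all the $\Theta_n$. Let $\Gamma_n$ be the group presented by $\Theta_1,\dots,\Theta_n$, with $\Gamma_0=F$. The Cayley graph $\Cay(\Gamma)$ has edges from $x$ to $xs$. We write $d$ for its metric and $|x|=d(x,1)$. A ball of radius $2M_k$ has at most $\beta_k$ elements.

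Every label-preserving map $\Theta_n\to\Cay(\Gamma)$ is an isometric embedding with convex image \cite[Lemma 2.15]{GS}. We call its image a \emph{relator of level $n$}. A geodesic common to two distinct relators is a piece in both. Hence
\begin{equation}\label{eq:piece}
\text{relators of girths $g,g'$ sharing a geodesic of length $\ge\min(g,g')/1000$ are equal.}
\end{equation}
Since $\Gamma$ contains all the $\Theta_n$ isometrically, it does not have property A \cite{W11}, so it is not exact.

The next lemma is a weak form of Strebel's description of geodesic triangles \cite{Str}.

\begin{lemma}\label{lem:triangle}
Let $e$ be an edge of one side of a geodesic triangle in $\Cay(\Gamma)$, and suppose that $e$ lies on neither of the other sides. Then there are a relator $T$, of girth $g$ say, and a cycle $C\subseteq T$ through $e$, such that all but at most $0.009g$ edges of $C$ lie on the triangle.
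\end{lemma}

\begin{proof}
By the graphical van Kampen lemma (\cite[Lemma 2.13]{Gru}, \cite[Section 1]{GS}), the triangle bounds a possibly singular disc diagram whose faces are labelled by cycles of the $\Theta_n$ and whose interior arcs are pieces. The boundary path traverses $e$ only once, so $e$ lies on a face $\Pi_0$. Let $D$ be the maximal nonsingular disc containing $\Pi_0$. A geodesic has no nontrivial closed subpath, so $\partial D$ is divided by at most three corners into subpaths of the sides. If $D=\Pi_0$, there is nothing more to prove.

Otherwise, suppress the vertices of degree two in $D$. For a face $\Pi$, let $o(\Pi)$ and $i(\Pi)$ be its numbers of exterior and interior arcs. All vertices now have degree at least three, so Euler's formula, in the form given in \cite{Str}, yields
$$\sum_\Pi\kappa(\Pi)\ge6,\qquad\text{where }\kappa(\Pi)=6-2o(\Pi)-i(\Pi).$$
If $o(\Pi)=0$, then $i(\Pi)>1000$. If $o(\Pi)\ge2$, then $i(\Pi)\ge2$. In both cases $\kappa(\Pi)\le0$. So a face with $\kappa(\Pi)>0$ has one exterior arc and between one and three interior arcs. Its exterior arc is longer than half its perimeter, hence is not geodesic, and must contain a corner in its interior.

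There are thus at most three faces with $\kappa>0$, and each has $\kappa\le3$. It follows that $\kappa(\Pi_0)\ge-3$, and so $i(\Pi_0)\le9$. Take for $C$ the image of $\partial\Pi_0$.
\end{proof}

\subsection{Localization near the relators}

\begin{proposition}\label{prop:partition}
For every $k\ge1$ there are a family $\cT$ of relators and single vertices of $\Cay(\Gamma)$, and nonnegative unit vectors $\varphi(x)=(\varphi_T(x))_T\in\ell^2(\cT)$ for $x\in\Gamma$, such that
$$\norm{\varphi(x)-\varphi(y)}\le\frac{10}k\,d(x,y),\qquad \varphi_T(x)=0\ \text{ if }d(x,T)>5r_k.$$
\end{proposition}

\begin{proof}
Write $M=M_k$, $\beta=\beta_k$ and $r=r_k$, so that $M<r$. Call a relator \emph{small} if its level is at most $k$, and \emph{large} otherwise. Small relators have diameter at most $M$. By \eqref{eq:lacunary}, large relators have girth at least $10^4r$.

For each $x$, fix a geodesic $\gamma_x:[0,|x|]\to\Cay(\Gamma)$ from $x$ to $1$. We say that $x$ is \emph{deep in} a large relator $T$ of girth $g$ if
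$$|x|\ge g/4\qquad\text{and}\qquad\gamma_x([4r,g/4])\subseteq T.$$
If $|x|\ge4r$, let $v(x)$ be the vertex of $\gamma_x$ with $|v(x)|=r\lfloor|x|/r\rfloor-3r$. It occurs at a time in $[3r,4r)$. If $|x|<4r$, let $v(x)=1$.

We first record a consequence of Lemma~\ref{lem:triangle}. Suppose that $d(x,y)\le r$, and let $\tau$ be a geodesic from $x$ to $y$. Let $e$ be an edge of $\gamma_x$ that starts at a time at least $3r$ and does not lie on $\gamma_y$. The lemma gives a cycle $C\ni e$ in a relator of some girth $g$. If this relator is small, $C$ does not meet $\tau$. If it is large, $\tau$ has at most $10^{-4}g$ edges. A geodesic contains at most half of the edges of $C$, and $C$ has length at least $g$. Therefore
\begin{equation}\label{eq:half}
\text{each of $\gamma_x$ and $\gamma_y$ contains at least $0.49g$ edges of $C$.}
\end{equation}

\medskip\noindent\emph{Claim 1. If $d(x,y)\le r$ and $x$ is not deep in any large relator, then $d(v(x),\gamma_y)\le M$.}

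We may assume that $|x|\ge4r$, and that the edge $e$ of $\gamma_x$ starting at $v(x)$ does not lie on $\gamma_y$. Let $C\subseteq T$ be as above. By convexity and \eqref{eq:half}, $T\cap\gamma_x$ is a subpath of length at least $0.49g$ which starts before time $4r$. If $T$ were large, $x$ would be deep in $T$. So $T$ is small. It contains $v(x)$ and meets $\gamma_y$, which proves the claim.

\medskip\noindent\emph{Claim 2. If $d(x,y)\le r$, $x$ is deep in $T$ and $y$ is deep in $T'$, then $T=T'$.}

Let $g\le g'$ be the girths of $T$ and $T'$; the other case is symmetric. Say that an edge has \emph{height} $h$ if its endpoints have word lengths $h$ and $h+1$. Let $W$ be the set of heights of the edges of $\gamma_x([0.05g,0.2g])$. These edges lie in $T$. Since $r\le10^{-4}g$, the edges of $\gamma_y$ with height in $W$ lie in $T'$, and no edge of $\tau$ has height in $W$. By convexity and \eqref{eq:piece}, it suffices to find $g/1000$ edges of $\gamma_y$ which lie in $T$ and have height in $W$.

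If all the edges of $\gamma_x([0.1g,0.15g])$ lie on $\gamma_y$, they suffice. Otherwise, choose one such edge $e$ that is not on $\gamma_y$. We obtain a cycle $C\ni e$ in a relator $T''$ of girth $g''$. By \eqref{eq:half}, the subpath $T''\cap\gamma_x$ has length at least $0.49g''$. As it contains $e$, it overlaps $\gamma_x([0.05g,0.2g])$ in length at least $\min(0.49g'',0.04g)$. Hence $T''=T$ by \eqref{eq:piece}.

The heights of the edges of $C$ form an interval of integers. This interval contains the height of $e$, and it has at least $0.49g$ elements by \eqref{eq:half}. It therefore contains at least $0.04g$ elements of $W$. Since $C$ is a cycle, each of these is the height of at least two edges of $C$. At most one of them lies on $\gamma_x$, and none lies on $\tau$. By Lemma~\ref{lem:triangle}, for all but $0.009g$ of these heights there is such an edge on $\gamma_y$. This gives at least $0.031g$ edges, and proves the claim.

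\medskip
Let $c(x)$ be the large relator in which $x$ is deep, if there is one, and let $c(x)=\{v(x)\}$ otherwise. Then $d(x,c(x))\le4r$. Let $\cT$ be the set of values of $c$.

Consider a ball of radius $r/2$ about a point $y$. By Claim 2, at most one relator occurs as a value of $c$ on this ball. For the remaining points $x$ of the ball, either $v(x)=1$ or $|v(x)|$ takes one of at most two values. By Claim 1, $v(x)$ is within $2M$ of the vertex of $\gamma_y$ that has word length $|v(x)|$. So $c$ takes at most $2\beta+2\le3\beta$ values on the ball.

Define
$$f_T(x)=\max\{0,\ r/2-d(x,c^{-1}(T))\},\qquad \varphi(x)=f(x)/\norm{f(x)}.$$
The vector $f(x)\in\ell^2(\cT)$ has at most $3\beta$ nonzero coordinates and norm at least $r/2$. Each coordinate is $1$-Lipschitz in $x$. Consequently
$$\norm{\varphi(x)-\varphi(y)}\le\frac{2\sqrt{6\beta}}{r/2}\,d(x,y)\le\frac{10}k\,d(x,y).$$
The support condition follows from $d(x,c(x))\le4r$.
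\end{proof}

\section{A norm estimate on the maximal crossed product}\label{sec:norm}

\subsection{A locally finite extension}

Fix a base vertex in each $\Theta_n$. Let $H_n\le F$ be the finitely generated free group formed by the labels of the closed paths at this vertex.

\begin{lemma}\label{lem:quotients}
For every $n$ there is a homomorphism $\theta_n:F\to Q_n$ onto a finite group, factoring through $\Gamma_{n-1}$, with the following property. Let $D$ be a square matrix over $\C[H_n]$ of size at most $n|\Theta_n|$, whose entries are supported on words of length at most $3\diam\Theta_n$. Then
\begin{equation}\label{eq:deep}
\norm D_{C^*(H_n)}\le\Bigl(1+\frac1n\Bigr)\norm{\theta_n(D)}_{C^*(\theta_n(H_n))}.
\end{equation}
\end{lemma}

\begin{proof}
After padding with zeros, the matrices in question form a finite-dimensional space. By Theorem~\ref{thm:free}(2), their norms in the finite quotients of $H_n$ increase to their maximal norms along a cofinal sequence of quotients. Dini's theorem on the unit sphere gives a normal subgroup $H'\le H_n$ of finite index such that \eqref{eq:deep} holds with $H_n/H'$ in place of $\theta_n(H_n)$.

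Consider $\Theta_1,\dots,\Theta_{n-1}$ together with the universal cover of $\Theta_n$. This family presents $\Gamma_{n-1}$. It satisfies the $Gr'(1/6)$ condition of \cite{GS}, because the last member has no cycles and the pieces in the other members are pieces of the original family. By \cite[Lemma 2.15]{GS}, the universal cover embeds isometrically in $\Cay(\Gamma_{n-1})$. So $H_n\to\Gamma_{n-1}$ preserves word length. In particular it is injective, and $H'$ is a quasiconvex subgroup of $\Gamma_{n-1}$.

In a hyperbolic group acting properly and cocompactly on a CAT(0) cube complex, quasiconvex subgroups are separable, by the theorems of Agol \cite{Agol} and Haglund--Wise \cite{HW}. By Theorem~\ref{thm:osajda}(2), there is therefore a finite quotient $Q_n$ of $\Gamma_{n-1}$ which separates $H'$ from representatives of its other cosets in $H_n$. Then $H_n\cap\ker\theta_n\subseteq H'$. Thus $\theta_n(H_n)$ maps onto $H_n/H'$, and \eqref{eq:deep} follows.
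\end{proof}

Write $\bar w$ for the image in $\Gamma$ of $w\in F$, and define
$$\theta:F\to\Gamma\times\prod_nQ_n,\qquad\theta(w)=\bigl(\bar w,(\theta_n(w))_n\bigr).$$
Set
$$G=\theta(F),\qquad N=\bigoplus_nQ_n,\qquad\hG=NG.$$
A word that is trivial in $\Gamma$ is trivial in $\Gamma_{n-1}$, and hence in $Q_n$, for all large $n$. So the projection $\hG\to\Gamma$, $g\mapsto\bar g$, has the locally finite kernel $N$.

For each $j$ there is a direct product decomposition
$$\hG=N_j\times\hG_j,\qquad N_j=Q_1\times\dots\times Q_j,$$
where $\hG_j$ consists of the elements with trivial coordinates in $Q_1,\dots,Q_j$. Let $\theta^j:F\to\hG_j$ be $\theta$ followed by the projection. Then
\begin{equation}\label{eq:lift}
\bar g=\bar w\quad\Longrightarrow\quad g\in N_j\,\theta^j(w)\ \text{ for all large }j.
\end{equation}

\subsection{The norm estimate}

The group $\hG$ acts on $\ell^\infty(\Gamma)$ by $(g\cdot f)(x)=f(x\bar g)$. Up to the inversion of $\Gamma$, this is the usual translation action on $\beta\Gamma$.

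\begin{theorem}\label{thm:norm}
The action of $\hG$ on $\ell^\infty(\Gamma)$ has weak containment.
\end{theorem}

\begin{proof}
For a group $\Lambda$ and an element of $B(\cH)\odot\C[\Lambda]$, write $\norm{\cdot}_{\max}$ for the norm in $B(\cH)\otimes_{\max}C^*(\Lambda)$ and $\norm{\cdot}_r$ for the norm in $B(\cH)\otimes_{\min}C^*_r(\Lambda)$. Both norms are contracted by ucp maps on the first factor, and the maximal norm is contracted by group homomorphisms.

Fix $\varepsilon>0$ and a finite sum $a=\sum_ga_gu_g\in\ell^\infty(\Gamma)\rtimes_{\rm alg}\hG$. Let $(\rho(g)\xi)(x)=\xi(x\bar g)$ on $\ell^2(\Gamma)$, and put
$$A=\sum_ga_g\rho(g)\otimes g\in B(\ell^2(\Gamma))\odot\C[\hG].$$
Fell's absorption principle gives $\norm A_r=\norm a_r$. The action $\operatorname{Ad}\rho$ is inner, so $bu_g\mapsto b\rho(g)\otimes g$ identifies $B(\ell^2(\Gamma))\rtimes_{\max}\hG$ with $B(\ell^2(\Gamma))\otimes_{\max}C^*(\hG)$. The conditional expectation onto the diagonal $\ell^\infty(\Gamma)$ is equivariant. Hence $\norm a_{\max}\le\norm A_{\max}$.

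\medskip\noindent\emph{Step 1: localization.}
Choose $k$ with $50k^{-2}\sum_g\norm{a_g}\,|\bar g|^2\le\varepsilon$, and apply Proposition~\ref{prop:partition}. The sets $U_T=\{x:\varphi_T(x)\ne0\}$ are finite. On $\cH=\bigoplus_T\ell^2(U_T)$, consider the isometry and the ucp map
$$V\delta_x=(\varphi_T(x)\delta_x)_T,\qquad\Psi(b)=\bigoplus_T1_{U_T}b1_{U_T}.$$
The $(x,y)$ entry of $V^*\Psi(b)V$ is $\langle\varphi(x),\varphi(y)\rangle b_{xy}$, and
$$0\le1-\langle\varphi(x),\varphi(y)\rangle\le50k^{-2}d(x,y)^2.$$
The operator $a_g\rho(g)$ has entries only at the positions $(x,x\bar g)$. Thus $B=(\Psi\otimes\mathrm{id})(A)=\bigoplus_TB_T$ satisfies
\begin{equation}\label{eq:local}
\norm a_{\max}\le\norm B_{\max}+\varepsilon,\qquad\norm B_r\le\norm a_r.
\end{equation}

\noindent\emph{Step 2: lifting to a free group.}
For each $T$ and $x\in U_T$, choose a vertex $p(x)\in T$ and a word $w_x$ of length at most $5r_k$ that labels a path from $p(x)$ to $x$. These choices depend on $T$. The diagonal unitary with entries $\theta(w_x)$ involves only finitely many group elements, so it belongs to $B(\cH)\odot\C[\hG]$. Conjugation by it changes neither norm. After this conjugation,
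$$B=\sum_{h\in I}b_h\otimes h,$$
where $I\subseteq\hG$ is finite and each $b_h$ is block diagonal. Each $b_h$ has a bounded number of nonzero entries in every row and column. Moreover, $(b_h)_{xy}\ne0$ implies $\bar h=p(x)^{-1}p(y)$.

Let $\ell=\max_{h\in I}|\bar h|$. For every nonzero entry $(x,y)$ of $B_T$, let $w_{xy}$ be the label of a geodesic in $T$ from $p(x)$ to $p(y)$. Since $T$ is isometrically embedded, $w_{xy}$ has length at most $\ell$. By \eqref{eq:lift}, we can fix $j$ such that $h\in N_j\theta^j(w)$ whenever $h\in I$, $w$ has length at most $\ell$, and $\bar h=\bar w$. Let $h_{(j)}$ be the $N_j$-component of $h$. Define $\widetilde B=\bigoplus_T\widetilde B_T$ by
$$(\widetilde B_T)_{xy}=\sum_{h\in I}(b_h)_{xy}\,(h_{(j)},w_{xy})\in\C[N_j\times F].$$
Only finitely many group elements occur. Their coefficients are bounded operators, by the bound on rows and columns. So $\widetilde B\in B(\cH)\odot\C[N_j\times F]$, and the homomorphism $\mathrm{id}\times\theta^j:N_j\times F\to\hG$ sends $\widetilde B$ to $B$.

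Choose an integer
$$n_0\ge\max\{j,\ 1/\varepsilon,\ |N_j|(2|S|+1)^{5r_k}\}.$$
Write $B=B'\oplus B''$, where $B''$ consists of the blocks of the relators of level greater than $n_0$. Decompose $\widetilde B$ in the same way. The maximal norm of $B$ is the larger of those of $B'$ and $B''$.

In each $T$ fix a base vertex. For a relator, take the image of the base vertex of $\Theta_n$ under a label-preserving isomorphism onto $T$. For $t\in T$, let $z_t$ be the label of a geodesic in $T$ from the base vertex to $t$.

\medskip\noindent\emph{Step 3: the blocks of bounded size.}
The sets $T$ occurring in $B'$ have bounded diameter. So the diagonal unitary with entries $\theta(z_{p(x)})$ on these blocks lies in the algebraic tensor product. After conjugation by it, $B'$ is supported on a finite subset of $N$, and hence on a finite subgroup of $\hG$. Therefore
$$\norm{B'}_{\max}=\norm{B'}_r\le\norm a_r.$$

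\noindent\emph{Step 4: the relators of high level.}
The algebra $B(\cH)\otimes\C[N_j]$ is a finite direct sum of algebras of the form $B(\cH')$. So Theorem~\ref{thm:free}(1) gives
$$\norm{B''}_{\max}\le\norm{\widetilde B''}_{\max}=\norm{\widetilde B''}_{B(\cH)\otimes_{\min}C^*(N_j\times F)}=\sup_T\norm{\widetilde B_T}_{C^*(N_j\times F)},$$
where the supremum is over the relators in $\cT$ of level greater than $n_0$.

Fix such a relator $T$, of level $n$. Let $D$ be the conjugate of the finite matrix $\widetilde B_T$ by the diagonal matrix with entries $z_{p(x)}$. The word $z_{p(x)}w_{xy}z_{p(y)}^{-1}$ labels a closed path at the base vertex of $T$. It thus belongs to $H_n$ and has length at most $3\diam\Theta_n$. Using the regular representation of $N_j$, regard $D$ as a matrix over $\C[H_n]$. Its size is
$$|N_j|\,|U_T|\le|N_j|\,(2|S|+1)^{5r_k}|\Theta_n|\le n|\Theta_n|.$$
By Lemma~\ref{lem:quotients},
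$$\norm{\widetilde B_T}_{C^*(N_j\times F)}\le\norm D_{C^*(N_j\times H_n)}\le(1+\varepsilon)\norm{\theta_n(D)}_{C^*(N_j\times\theta_n(H_n))}.$$

The group $H_n$ has trivial image in $\Gamma$, and in $Q_i$ for every $i>n$. Hence $\theta^j(H_n)$ is a finite subgroup of $Q_{j+1}\times\dots\times Q_n$, and it maps onto $\theta_n(H_n)$. The last norm is therefore at most the norm of the image of $D$ over the finite subgroup $N_j\times\theta^j(H_n)$ of $\hG$. That image is unitarily conjugate to $B_T$, so its norm is $\norm{B_T}_r\le\norm a_r$. Thus
$$\norm{B''}_{\max}\le(1+\varepsilon)\norm a_r.$$

Combining Steps 3 and 4 with \eqref{eq:local}, we obtain $\norm a_{\max}\le(1+\varepsilon)\norm a_r+\varepsilon$. Since $\varepsilon$ was arbitrary, the two norms agree.
\end{proof}

\section{Proof of the main theorems}\label{sec:main}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Amenability implies weak containment. Conversely, suppose that $\cG$ has weak containment. By Proposition~\ref{prop:gap}, $(X,d)$ has property A. By Lemma~\ref{lem:infinity}, $\cG$ is strongly amenable at infinity, and so it is amenable by Theorem~\ref{thm:kranz}.
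\end{proof}

For a discrete group $\Lambda$, the action on $\beta\Lambda$ is free. Any minimal subset $M\subseteq\beta\Lambda$ is a model of the universal minimal flow. It is an equivariant retract of $\beta\Lambda$, by right multiplication with an idempotent of $M$; see \cite{Ell}. In particular $M$ is Stonean.

The algebra $C(\partial_F\Lambda)$ is $\Lambda$-injective, so $\partial_F\Lambda$ is Stonean as well. The action on $\partial_F\Lambda$ is amenable exactly when $\Lambda$ is exact, and free exactly when $\Lambda$ is $C^*$-simple. Its kernel is the amenable radical \cite{KK,BKKO}. Theorem~\ref{thm:A} now gives the following.

\begin{corollary}
A countable group is exact if and only if its universal minimal flow has weak containment. A countable $C^*$-simple group is exact if and only if its action on the Furstenberg boundary has weak containment.
\end{corollary}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
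Let $G$ and $\Gamma$ be as in Section~\ref{sec:norm}. The group $G$ is finitely generated, and the kernel of $G\to\Gamma$ is locally finite. Hence $C^*_r(\Gamma)$ is a quotient of $C^*_r(G)$. Quotients of exact $C^*$-algebras are exact \cite{BO}, so $G$ is not exact. Consequently no action of $G$ on a nonempty compact space is amenable. It remains to establish weak containment.

(1) The action of $G$ on $\beta\Gamma$ has weak containment by Theorem~\ref{thm:norm} and Lemma~\ref{lem:perm}(1). Since the kernel of $G\to\Gamma$ is amenable, $\partial_FG=\partial_F\Gamma$. Evaluation along an orbit embeds $C(\partial_F\Gamma)$ equivariantly in $\ell^\infty(\Gamma)$. By $\Gamma$-injectivity, the image is the range of an equivariant conditional expectation. So Lemma~\ref{lem:perm}(1) applies again.

(2) Let $M\subseteq\beta\Gamma$ be a minimal subset. It is an equivariant retract, so the action of $\hG$ on $M$ has weak containment by Lemma~\ref{lem:perm}(1). So does the action of each subgroup $\hG_j$.

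Let $\hG$ act by left translation on the profinite group $P=\prod_nQ_n$ and on its quotients $N_j$. The diagonal action on $M\times P$ is free, because $\Gamma$ acts freely on $M$ and $N$ acts freely on $P$. The decomposition $\hG=N_j\times\hG_j$ gives, for both completions,
$$C(M\times N_j)\rtimes\hG\cong B(\ell^2(N_j))\otimes\bigl(C(M)\rtimes\hG_j\bigr).$$
Thus $M\times N_j$ has weak containment for $\hG$, and hence for $G$.

Choose a minimal $G$-subset $X_\infty\subseteq M\times P$, and let $X_j$ be its image in $M\times N_j$. The set $X_j$ is minimal and projects onto $M$. Its right translates by $N_j$ are therefore finitely many minimal sets which cover $M\times N_j$. Distinct minimal sets are disjoint, so $X_j$ is clopen, and it has weak containment by Lemma~\ref{lem:perm}(1). The union of the algebras $C(X_j)$ is dense in $C(X_\infty)$. By Lemma~\ref{lem:perm}(2), the free minimal action of $G$ on $X_\infty$ has weak containment.

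For each $g\ne1$ in $G$, choose a finite partition of $X_\infty$ into clopen sets $U$ with $gU\cap U=\varnothing$. Apply Lemma~\ref{lem:perm}(3) to the indicator functions of all these sets. We obtain a totally disconnected metrizable factor $X$ of $X_\infty$ on which the action is free, minimal, and has weak containment. Since $G$ is infinite, $X$ has no isolated point, so it is a Cantor set. The reduced crossed product of a free minimal action is simple \cite{AS}, and here it equals the maximal one.
\end{proof}

\end{document}
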